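\documentclass{amsart}
\usepackage{amssymb,enumitem}
\newcommand{\E}{\mathbf E}\renewcommand{\P}{\mathbf P}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}\newcommand{\be}{\mathbf e}
\newcommand{\tree}{\mathcal T}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[A cube-root bound on the number of highways]{The number of highways in planar first-passage percolation grows at most like the cube root}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hammersley and Welsh asked how many edges of the tree of infinite geodesics from the origin meet the circle of radius $r$. For first-passage percolation on $\Z^2$ with exponential weights we prove that this number is at most $r^{1/3+o(1)}$, almost surely and in expectation. This is the exponent predicted by KPZ scaling, and the proof assumes nothing about curvature. We also show that the exponent $1/3$ is attained unless the boundary of the asymptotic shape has zero curvature almost everywhere.
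\end{abstract}

\maketitle

\section{Introduction}

In the Euclidean plane, the rays issuing from a point cover everything. When the metric is perturbed at random, shortest paths to nearby destinations share their best stretches, and the rays are funnelled into a thin tree. Hammersley and Welsh~\cite{HW} called the edges of this tree \emph{highways}, and asked how fast the number of highways meeting the circle of radius $r$ grows. The scaling theory of Kardar, Parisi and Zhang~\cite{KPZ} predicts the answer. A geodesic of length $r$ should wander a distance $r^{2/3}$, distinct highways should be about that far apart, and so there should be about $r^{1/3}$ of them.

Predictions of this kind can be verified in integrable models; see for instance~\cite{BHS}. Much less is known for first-passage percolation. Following work of Coupier~\cite{Cou} on isotropic and integrable models, Ahlberg, Hanson and Hoffman~\cite{AHH} proved that the expected number of highways is $o(r)$. Dembin, Elboim and Peled~\cite{DEP} obtained a power saving: the expected fraction of a large square covered by highways is at most an inverse power of its side. Recent manuscripts of OpenAI rule out bigeodesics~\cite{OA1} and, for exponential weights, prove that the asymptotic shape is differentiable and strictly convex~\cite{OA2}. These results are qualitative and give no exponent.

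In this paper we prove the upper bound with the predicted exponent.

\subsection{Model description and result}

Give the edges of $\Z^2$ independent mean-one exponential weights. Let $T(\pi)$ be the total weight of a path $\pi$, and $T(x,y)$ the least weight of a path from $x$ to $y$. The minimizing path is the {\bf geodesic} from $x$ to $y$. Let $\tree_0$ be the union of the infinite geodesics that start at the origin, and let $f_r$ be the number of edges of $\tree_0$ that meet the circle $\{|x|=r\}$.

\begin{theorem}\label{thm:upper}
For all $\eps,A>0$ and all large $r$ we have $\P(f_r>r^{1/3+\eps})\le r^{-A}$. Moreover $f_r\le r^{1/3+o(1)}$ almost surely, and $\E f_r\le r^{1/3+o(1)}$.
\end{theorem}

Let $\mu$ be the {\bf time constant}, the norm given by $\mu(x)=\lim T(0,nx)/n$. Its unit ball is the {\bf asymptotic shape}. The exponent in Theorem~\ref{thm:upper} is exact as soon as the shape has any curvature in the pointwise sense.

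\begin{theorem}\label{thm:lower}
Suppose that $s\mapsto\mu(1,s)$ has a positive second derivative on a set of positive Lebesgue measure. Then $f_r=r^{1/3+o(1)}$ almost surely, and $\E f_r=r^{1/3+o(1)}$.
\end{theorem}

The hypothesis of Theorem~\ref{thm:lower} is far weaker than Newman's uniform curvature condition~\cite{New}, but we do not prove it. Theorem~\ref{thm:upper} does not use it.

\subsection{The asymptotic shape}

We use one recent result about the shape, the differentiability part of~\cite[Theorem~1.1]{OA2}. That part has been formalized in Lean. We do not use strict convexity.

\begin{theorem}[\cite{OA2}]\label{thm:C1}
For exponential weights, $\mu$ is continuously differentiable on $\R^2\setminus\{0\}$.
\end{theorem}

This gives no modulus of continuity for the gradient. The boundary may still be almost flat in some places and almost have corners in others. Since $f_r$ counts all directions at once, the proof has to work at these places too.

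\subsection{Outline of the proof}

We first show that passage times to a distant line, as functions of the starting point, fluctuate like a random walk. Grow two competing infections from two sources, and copy their territories into a new environment with one territory translated. The new environment is again i.i.d. Closing the gap between the territories by one row matters only where the optimal path touches the interface. Such contacts can be compared with the point where two geodesics merge, and there is at most one such point. This gives an upper bound on the increments. Opening the gap creates fresh shortcuts near that point, and this gives a lower bound.

The coupling is of the kind used by Benjamini and Schramm~\cite{BS} for covering maps, and extracting a strict gain from it is in the spirit of Martineau and Severo~\cite{MS}. That the variance of an increment should be governed by the merging of two paths was suggested by the integration by parts argument of Gu and Quastel~\cite{GQ} for the KPZ equation.

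Next we attach a fluctuation scale $\sigma$ to each supporting line of the shape. It is defined from $\mu$ alone, and the corresponding transversal scale is $\sigma^2$. By convexity, the supporting lines fall into $O(r^{1/3})$ classes at this resolution, however irregular the shape is.

Finally, each class carries only $r^{o(1)}$ highways. Many highways in one class would have to share a narrow tube, a path in a narrow tube is likely to be slow, and the BK inequality applies. This last step follows the counting of disjoint geodesics by Basu, Hoffman and Sly~\cite{BHS}, with our estimates replacing their integrable input.

\subsection{Outline of the paper}

Section~\ref{sec:geo} collects basic facts about geodesics. Section~\ref{sec:coupling} contains the two coupling estimates, and Section~\ref{sec:scale} the local fluctuation scale. The theorems are proved in Section~\ref{sec:highways}.

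\section{Geodesics in first-passage percolation}\label{sec:geo}

\subsection{Conventions}

Give each \emph{oriented} edge $e$ its own independent mean-one exponential {\bf clock} $\omega_e$, and add up clocks in the direction of travel. Dijkstra's algorithm uses an edge only in the direction away from the endpoint it reaches first. Hence $T(0,\cdot)$ and $\tree_0$ have the same law as before, and we use oriented clocks from now on. Their law is invariant under reversing all edges. Optimal paths are almost surely unique.

Column $t$ is $\{t\}\times\Z$, and the slab $[t,t']$ is the union of columns $t,\dots,t'$. A {\bf crossing} of the slab is a path inside it from column $t$ to column $t'$. If the starting points and end points of two crossings come in opposite orders, ties allowed, then the crossings share a vertex, at which their ends can be exchanged. Let $T_n(y,z)$ be the least weight of a crossing of $[0,n]$ from $(0,y)$ to $(n,z)$.

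Let $n$ be a large parameter. An event holds {\bf with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-A})$ for every $A$. We write $X\prec Y$, for deterministic $Y$, if $\|X\|_q\le C_{q,\eps}n^\eps Y$ for all $q\ge1$ and $\eps>0$. Then $|X|\le n^\eps Y$ w.o.p., simultaneously for polynomially many such variables.

All vertices are taken in $[-n^2,n^2]^2$. The weights and lengths of the optimal paths that we consider have polynomially bounded moments of all orders~\cite{Kes86}. Events that fail w.o.p. therefore contribute $O(n^{-A})$ to expectations, and we discard them.

\begin{lemma}\label{lem:basic}
Let $\eps>0$ and $R=\lceil\log^2n\rceil$. W.o.p., all clocks are at most $R$, every self-avoiding path with $R$ edges has a clock larger than $1/10$, and
\[
|T(x,y)-\mu(y-x)|\le|y-x|^{9/10}+n^\eps\qquad\text{for all }x,y.
\]
The last bound also holds when paths are confined to a slab of width at least $n$ containing $x$ and $y$.
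\end{lemma}

\begin{proof}
The first two claims are union bounds. Kesten~\cite{Kes93} and Alexander~\cite{Ale} give
\[
\P\big(|T(0,x)-\mu(x)|>|x|^{2/3}\big)\le Ce^{-c|x|^{1/6}}.
\]
This proves the third claim when $\ell=|y-x|\ge n^{\eps/2}$, and closer pairs are joined by a straight path. In a slab, move both endpoints $C\ell^{1/3}$ columns inward and concatenate geodesics between points at spacing $\ell^{1/3}$. These stay in the slab, and the total error is $O(\ell^{8/9})$.
\end{proof}

\subsection{Chords}

A {\bf chord} of a path is a vector $u'-u$, where $u$ precedes $u'$ on the path. Its {\bf normal} is $\nabla\mu(u'-u)$.

\begin{lemma}\label{lem:chord}
Let $\eps,\theta>0$. W.o.p., for every geodesic of the plane or of a slab of width at least $n$, any two chords of length at least $n^\eps$ have normals within $\theta$ of each other.
\end{lemma}

\begin{proof}
Let $v,u,u',v'$ lie in this order on the geodesic, with $|u'-u|\ge n^{\eps/2}$ and $|u'-u|\ge|v'-v|^{19/20}$. By Lemma~\ref{lem:basic},
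\[
\mu(u-v)+\mu(u'-u)+\mu(v'-u')\le\mu(v'-v)+o(|u'-u|).
\]
Subtract the supporting functional $\nabla\mu(v'-v)$ from each term. We find that it agrees with $\mu$ at $u'-u$ up to $o(|u'-u|)$. By compactness and Theorem~\ref{thm:C1}, the two normals differ by $o(1)$. Any chord of length at least $n^\eps$ is linked to the end-to-end chord by a bounded number of such steps.
\end{proof}

\subsection{Slopes and defects}

Put $\bar\mu=\mu(\be_2)$. For a {\bf slope} $p\in(-\bar\mu,\bar\mu)$ define
\[
\Lambda(p)=\min_s\,[\mu(1,s)-ps],\qquad\rho_p(t,y)=t\Lambda(p)+py .
\]
Then $\Lambda$ is positive and concave, and $\rho_p\le\mu$ is a supporting functional. Let $s(p)$ denote any minimizer, and let $\kappa=ds=-\Lambda''$. By Theorem~\ref{thm:C1}, the measure $\kappa$ charges every open interval.

By symmetry and differentiability, $\nabla\mu(\be_2)=(0,\bar\mu)$, while $\nabla\mu(1,1)$ has equal coordinates. Uniqueness of the supporting functional at $\be_2$ therefore gives $\partial_2\mu(1,1)<\bar\mu$. Fix $p_0<\bar\mu$ such that $s(p)>1$ for some $p<p_0$. All slopes below lie in a fixed compact subset of $(-\bar\mu,\bar\mu)$, and estimates are uniform on it.

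The {\bf defect} of a path $\pi$ with displacement $(t,y)$ is
\[
D_p(\pi)=T(\pi)-\rho_p(t,y).
\]
It is additive under concatenation. Concavity of $\Lambda$ gives, for $t\ge0$ and any slopes $q,q'$,
\begin{equation}\label{eq:tilt}
D_q(\pi)\le D_{q'}(\pi)+(q'-q)\big(y-ts(q)\big).
\end{equation}
If $t\le0$ then $\mu(t,y)-\rho_p(t,y)\ge c|(t,y)|$. So by Lemma~\ref{lem:basic}, w.o.p.,
\begin{equation}\label{eq:vertical}
D_p(\pi)\ge-n^\eps\quad\text{for every path that does not end to the right of its start.}
\end{equation}

Let $F(y)=F_n^p(y)$ be the least defect of a crossing of $[0,n]$ from $(0,y)$. We call the optimal crossing the {\bf forward $p$-geodesic}, and write $Z=Z^p$ for its vertical displacement. The process $F(y)$ is stationary. Backward $p$-geodesics, which have a prescribed end point and a free starting point, satisfy the same estimates by reversal.

Lemma~\ref{lem:basic} gives $F\prec n^{9/10}$. Joining two slabs by one edge gives $\E F_{n+n'+1}\le\E F_n+\E F_{n'}+1$, and hence
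\begin{equation}\label{eq:meanlower}
\E F_n\ge-1 .
\end{equation}

Finally, put
\[
g(z)=g_n^p(z)=\E T_n(0,z)-\rho_p(n,z).
\]
Subadditivity gives $g\ge0$. Exchanging ends gives $T_n(0,z+1)+T_n(1,z)\ge T_n(0,z)+T_n(1,z+1)$, so $g$ is convex on $\Z$.

\section{Moving sources along the competition interface}\label{sec:coupling}

\subsection{The coupling}

Work in the slab $[0,n]$. Two types $i=1,2$ start from vertices of column $0$ at prescribed times. Let $\tau_i(v)$ be the earliest time at which type $i$, on its own, reaches $v$, and put $\tau=\min(\tau_1,\tau_2)$. The type of $v$ is the one attaining the minimum. The fastest path to $v$ consists of vertices of that type.

A path that reaches a target vertex $(n,z)$ at time $t$ has {\bf value} $t-\rho_p(n,z)$. Let $Y_i$ be the least value for type $i$, attained by the path $\gamma_i$. The type with the smaller $Y_i$ is the {\bf winner}, and its path consists of vertices of its own type.

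Fix $k\in\Z$ and explore the vertices in order of $\tau$. When $v$ is reached, reveal its data: its outgoing clocks, and its mark if the targets are marked at random. Copy the data to the place $v$ if $v$ has type $1$, and to $v+k\be_2$ if it has type $2$, unless that place is already filled. At the end, fill the remaining places with independent data.

The data of $v$ are independent of the exploration before $v$ is reached. Hence the resulting configuration $\hat\omega$ has the original law. In $\hat\omega$, translate the starting points of type $2$ by $k\be_2$ and add $pk$ to their starting times. A path of either type whose vertices have all been copied then has the same value in $\hat\omega$.

\subsection{Closing the gap}

\begin{prop}\label{prop:U}
We have $F(0)-F(j)\prec\sqrt j$ for $1\le j\le n^{3/2}$. If $Z-z_0\prec W$ for deterministic $z_0$ and $W\ge1$, then $F-\E F\prec\sqrt W$.
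\end{prop}

\begin{proof}
Put $X_j=F(0)-F(j)$, and let $A_j$ be the event that the two forward geodesics meet. Start type $1$ from $(0,0)$ at time $0$, and type $2$ from $(0,j)$ at time $pj+c$. Every vertex of column $n$ is a target. Then
\[
\E\min(Y_1,Y_2)=\E F-\E(X_j-c)^+ .
\]
Apply the coupling with $k=-1$. Call a vertex of the winner's path a {\bf conflict} if its place was filled earlier by the other type. Following the translated winner's path in $\hat\omega$ costs at most one extra clock per conflict. So $\E(X_j-c)^+-\E(X_{j-1}-c)^+$ is at most the expected sum of these clocks. We claim that for every $\psi\ge0$,
\begin{equation}\label{eq:conflicts}
\int\psi(c)\,\E[\#\text{conflicts}]\,dc\le2\,\E[\psi(X_j);A_j].
\end{equation}

Suppose that type $1$ wins and $w$ is a conflict. Then $w'=w+\be_2$ has type $2$, and $\tau_2(w')<\tau_1(w)$. Let $e$ be the edge from $w'$ to $w$. Condition on all clocks except $\omega_e$, and use a star for quantities computed with $e$ deleted. The times $\tau_i(w')$ do not depend on $\omega_e$, and $\gamma_1$ avoids $w'$. So $c$ belongs to the set $S$ defined by
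\[
w\in\gamma_1^*,\qquad\tau_2(w')<\min\{\tau_1(w'),\tau_1^*(w)\},\qquad Y_1^*<Y_2^* .
\]
Since $w$ has type $1$, we also have $\omega_e\ge x(c):=\tau_1^*(w)-\tau_2(w')>0$. The conditional probability of this conflict is therefore at most $\mathbf 1_S(c)e^{-x(c)}$.

Now suppose that $c\in S$ and $\omega_e=x(c)$. Type $1$ gains nothing from $e$, so $\gamma_1=\gamma_1^*$. Type $2$ reaches $w$ through $e$ at the same time as type $1$. Hence $Y_2=Y_1$, that is $X_j=c$, and $\gamma_2$ joins $\gamma_1$ through $e$. The map $c\mapsto x(c)$ has derivative $-1$, and $e^{-x}$ is the density of $\omega_e$. Therefore
\[
\int\psi(c)\,\P(\text{type 1 wins and $w$ is a conflict})\,dc\le\E[\psi(X_j);\ \gamma_2\text{ joins }\gamma_1\text{ through }e].
\]
Two forward geodesics coincide once they meet, so the events on the right are disjoint as $w$ varies. Summing over $w$, and treating type $2$ symmetrically, proves~\eqref{eq:conflicts}.

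Let $\phi(x)=x^{2q}$, and integrate against $\phi''(c)\,dc$. Since $X_j$ has mean zero, we get
\[
\E\phi(X_j)-\E\phi(X_{j-1})\le2R\,\E[\phi''(X_j);A_j]+O(n^{-A}).
\]
The error term comes from clocks larger than $R$. It is negligible even after integration, because a conflict at $w$ forces $|c-X_j|\le\omega_e$.

Put $m_J=\max_{j\le J}\|X_j\|_{2q}$. Summing over $j$ and applying H\"older's inequality gives
\[
m_J^2\le C+CR\sum_{j\le J}\P(A_j)^{1/q}.
\]
This proves the first claim.

On $A_j$ the two geodesics have the same end point, so $\P(A_j)\le2\P(|Z-z_0|\ge j/2)$. By Markov's inequality the sum is at most $C(1+\|Z-z_0\|_{2q})$. Take $J=\lfloor n^{3/2}\rfloor$. W.o.p. $F(0)$ and $F(J)$ agree with functions of disjoint sets of clocks, so $\|F-\E F\|_{2q}\le m_J+1$. This proves the second claim.
\end{proof}

\subsection{Opening the gap}

\begin{prop}\label{prop:L}
Let $\eps>0$. For all large $m$, all $z\in\Z$ and $m^{3\eps}\le j\le m^2$,
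\[
g_m^p(z)+g_m^p(z+j)\ge m^{-\eps}\sqrt j .
\]
\end{prop}

\begin{proof}
We work in a much longer slab $[0,n]$, with $m^{20}\le n\le2m^{20}$. Put $M=\lceil n^{\eps/1000}\rceil$.

\smallskip
\emph{Step 1: Sparse targets and spread-out sources.}
Mark each vertex of column $n$ independently with probability $m^{-10}$. Only marked vertices are targets. Let $H(y)=H_n(y)$ be the least defect of a crossing from $(0,y)$ to a target. Then $H\prec n^{9/10}$, so the end-to-end normal of the optimal crossing is $\rho_p+o(1)$.

For each fixed $\theta>0$, w.o.p.,
\begin{equation}\label{eq:H}
|H(y)-H(y')|\le\theta|y-y'|+M\qquad\text{for all }y,y'.
\end{equation}
This is clear if $|y-y'|\ge n^{19/20}$ or $|y-y'|\le\sqrt M$. Otherwise, join $(0,y')$ to a vertex of the optimal crossing from $(0,y)$ at distance about $K|y-y'|$, where $K$ is a large constant. By Lemma~\ref{lem:chord} the chord to that vertex has normal close to $\rho_p$, and Lemma~\ref{lem:basic} gives~\eqref{eq:H}.

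Fix $p_*<\bar\mu$ larger than all slopes under consideration. The {\bf source at $x$} starts from every $(0,y)$, at time $p_*|y-x|+px$. Let $Y(x)$ be its least value. Thus
\[
Y(x)=\min_y\big[H(y)+p_*|y-x|-p(y-x)\big].
\]
Let type $1$ be the source at $0$, and let type $2$ be the source at $j$, delayed by $c$. Here $M^2\le j\le n^{1/4}$ and $|c|\le n$. Put $X_j=Y(0)-Y(j)$. We record three facts.

(i) W.o.p. $Y(x)=H(x)+O(M)$. Also, if a path with value at most $Y(x)+1$ visits a vertex $(t,y)$ with $t\le R$, then $|y-x|\le CM$.

The first claim follows from~\eqref{eq:H}. For the second, Lemma~\ref{lem:basic} shows that starting from $(0,y)$ instead costs at most $CM$ more, and~\eqref{eq:H} applies again.

(ii) With probability $1-o(1)$, the paths $\gamma_1$ and $\gamma_2$ share their last $R$ edges.

To see this, map $y$ to the vertex $R$ steps before the end of the optimal crossing from $(0,y)$. By planarity the fibres of this map are intervals. Its values lie within distance $R$ of a target, so the density of fibres is $O(R^2m^{-10})$. With probability $1-o(1)$ the map is therefore constant on $[-CM,j+CM]$, and by (i) this interval contains both starting points.

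(iii) W.o.p., no vertex of type $2$ lies more than $3M$ below a vertex of type $1$ in the same or an adjacent column.

Indeed, the starting times are $p_*$-Lipschitz and the starting point of a fastest path is optimal. By Lemma~\ref{lem:basic}, the end-to-end normal of a long fastest path has second coordinate at most $p_*+o(1)$ in absolute value. By Lemma~\ref{lem:chord}, no fastest path has a vertical chord of length $M$. Fastest paths of different types are disjoint, and those of type $1$ start lower. So they also first reach any given column lower, and (iii) follows.

\smallskip
\emph{Step 2: A strict gain.}
Apply the coupling with $k=4M$. By (iii), w.o.p. the fastest paths of both types are copied, so $\min(Y_1,Y_2)$ does not increase.

Put $\eta=1/R$ and $\delta=\eta/10$. Let $E_c$ be the event that $0<c-X_j<\delta$, that (ii) occurs, and that the w.o.p. statements above hold. We claim that
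\begin{equation}\label{eq:gain}
\E(X_{j+4M}-c)^+\ge\E(X_j-c)^++R^{-11}\P(E_c)-O(n^{-A}).
\end{equation}
We prove this by turning a configuration in $E_c$, in two stages, into one that has a shortcut in $\hat\omega$.

On $E_c$ we have $0<Y_2-Y_1<\delta$. Write $\gamma=\gamma_2$. Let $w$ be the first vertex $v$ of $\gamma$ that type $1$ can reach before time $\tau_2(v)$ by a path that otherwise avoids $\gamma$. By (ii), $w$ exists and is followed by at least $R$ edges of $\gamma$. By (i), and since $j\ge M^2$, it is more than $R$ columns from column $0$. Let $e$ be the first edge of $\gamma$ after $w$ whose clock exceeds $1/10$. It is among the next $R$ edges.

\emph{First modification.} Subtract $1/20$ from $\omega_e$. Add $\eta$ to every clock pointing into $w$. Add $3\eta$ to every clock off $\gamma$ that points into a vertex of $\gamma$ after $w$, up to and including the initial vertex of $e$.

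The value of $\gamma$ becomes $Y_2+\eta-1/20$. A path of either type that avoids $e$ has value at least $Y_1$. One that uses $e$ without following $\gamma$ from $w$ has value at least $Y_1+3\eta-1/20$. Both bounds exceed the new value of $\gamma$. Hence $\gamma$ is still optimal for type $2$, and the optimal path of type $1$ follows $\gamma$ from $w$. Type $1$ reaches $w$ first, by less than $\delta$.

Before the modification, type $1$ could not reach any $v\in\gamma$ before time $\tau_2(v)-\delta$. So a path of type $1$ that first touches $\gamma$ at or after $w$ now does so later than the old $\tau_2(w)$. It follows that the vertices of $\gamma$ before $w$ have type $2$, and $w$ is the first vertex of $\gamma$ of type $1$.

Thus $\gamma$ and $w$ can be read off from the new configuration, and there are at most $R$ choices for $e$. The total amount added to clocks is $O(R\eta)=O(1)$. So the image of $\P$ restricted to $E_c$ has density at most $CR$ with respect to $\P$.

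\emph{Second modification.} Now let $\tau$ and $Y_i$ refer to the configuration just obtained, and put $t=\tau(w)-0.8\eta$. Call the parts of $\gamma_1$ and $\gamma_2$ before $w$ the {\bf arms}. They are disjoint, and every vertex on them has $\tau\le t-0.1\eta$.

Close the arms and $w$ into a Jordan curve by a path through column $-1$. The rest of $\gamma$ lies outside this curve. Hence the sector at $w$ between the two arms that does not contain the outgoing edge lies inside it. This sector consists of one or two unit squares. Their boundary contains a path $a_0,\dots,a_l$, with $l\in\{2,4\}$, that avoids $w$ and goes from the last vertex of the first arm to the last vertex of the second.

Put $\zeta=\eta/100$ and $\ell_i=(t-\tau(a_i))^+$. If the clock from $a_i$ to $a_{i+1}$ exceeds $\ell_i+\zeta$, replace it by an independent uniform variable on $[\ell_i,\ell_i+\zeta]$.

A path that uses a replaced clock finishes that step at time $t$ or later. So vertices with $\tau<t$ keep their times and types. After its last replaced clock, such a path must visit an arm or $w$ before it can end at a target. If it visits an arm, its value is at least $Y_1+0.1\eta>Y_2$. If it visits $w$, it arrives no earlier than $t+\eta>\tau_2(w)$. Hence $\gamma_1$, $\gamma_2$ and $w$ are unchanged.

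Each replaced clock has decreased, and its conditional density is at most $1/\zeta$. Since $\P(\omega_e\ge x)$ equals the exponential density at $x$, this modification multiplies the density bound by at most $C\zeta^{-4}$. The resulting configurations therefore form an event of probability at least $cR^{-5}\P(E_c)$.

\emph{The shortcut.} Consider a resulting configuration in which (iii) holds. By induction on $i$, every $a_i$ is now reached by time $t+4\zeta$. The vertex $a_0$ has type $1$ and $a_l$ has type $2$. Let $a_i$ be the last one of type $1$. In $\hat\omega$, type $1$ reaches $a_i$ along its copied fastest path, and then reaches $a_{i+1}$ by time $t+5\zeta$.

By (iii), nothing was copied to the places $a_{i+1},\dots,a_l$, so their clocks are fresh. With probability at least $c\zeta^4$, the clocks along $a_{i+1},\dots,a_l,w$ are all at most $\zeta$. Type $1$ then reaches $w$ by time $t+9\zeta<\tau(w)-\eta/2$, and continues along the copied path. So $\min(Y_1,Y_2)$ decreases by at least $\eta/2$. The expected gain is at least $cR^{-10}\P(E_c)$, which proves~\eqref{eq:gain}.

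\smallskip
\emph{Step 3: A lower bound on increments.}
Let $j\ge M^5$ and $b=\max(1,40\,\E|X_j|)$, and suppose $b\le\sqrt j$. Define $\phi$ by $\phi(0)=\phi'(0)=0$ and $\phi''=b^{-1}\mathbf 1_{[-b,b]}$. Then $\phi(x)\le|x|$, and $\phi(x)\ge b/8$ for $|x|\ge b/2$.

Consider the values $j'\in[M^2,j]$ congruent to $j$ modulo $4M$. By~\eqref{eq:gain}, $\E\phi(X_{j'})$ increases with $j'$, up to negligible errors. Hence $\P(|X_{j'}|\le b/2)\ge3/4$ for each of them. By~\eqref{eq:gain} and (ii), each step then increases $\E\phi$ by at least $R^{-11}\delta/(3b)$. There are at least $j/(8M)$ steps, so $b^2\ge cj/(MR^{12})$. In all cases, using (i),
\begin{equation}\label{eq:Hlower}
\E|H(0)-H(j)|\ge\sqrt j/M-CM .
\end{equation}

\smallskip
\emph{Step 4: Return to scale $m$.}
Since $|\E H_n|\le n^{9/10+o(1)}$, we can choose $n\in[m^{20},2m^{20}]$ with $\E H_{n+m+1}\ge\E H_n-1$. Put the targets on column $n+m+1$. Let $H_0$ be the least defect from the origin. Let $H'(z)$ be the least defect from $(m+1,z)$ within the slab $[m+1,n+m+1]$. Let $U(z)$ be the defect of the best crossing of $[0,m]$ from the origin to $(m,z)$, followed by the edge to $(m+1,z)$. Then
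\[
\Delta(z):=U(z)+H'(z)-H_0\ge0,\qquad\E\Delta(z)\le g_m^p(z)+2 .
\]
The processes $U$ and $H'$ are independent, and $H'$ is stationary. Therefore
\[
g_m^p(z)+g_m^p(z+j)+4\ge\E|\Delta(z)-\Delta(z+j)|\ge\tfrac12\E|H'(z)-H'(z+j)| .
\]
Together with~\eqref{eq:Hlower}, this proves the proposition.
\end{proof}

\section{The local fluctuation scale}\label{sec:scale}

Define
\[
a_n(p)=\sup\big\{a:\ na^2\kappa([p-a,p+a])\le1\big\},\qquad\sigma_n(p)=1/a_n(p),
\]
where the interval is required to lie in $(-\bar\mu,\bar\mu)$. Where $\kappa$ has a positive density, $\sigma_n$ is of order $n^{1/3}$.

Since $\kappa$ charges every interval, $a_n\to0$ uniformly on compact sets. The definition also shows that $a_n$ is $1$-Lipschitz in $p$, that $\sigma_n\le C\sqrt n$, and that
\begin{equation}\label{eq:scaling}
\sigma_n\le\sigma_{n'}\le\sqrt{n'/n}\;\sigma_n\qquad\text{for }n\le n'.
\end{equation}

\subsection{Upper bounds}

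\begin{prop}\label{prop:F}
We have $F_n^p\prec\sigma_n(p)$.
\end{prop}

\begin{proof}
We know that $F_n^p\prec n^\beta\sigma_n(p)$ for $\beta=9/10$. It suffices to show that this bound, for some $\beta\le9/10$, implies the same bound for $\beta/2$.

Put $q=p\pm a_n(p)/2$. Then $\sigma_n(q)\le2\sigma_n(p)$ and $n|s(q)-s(p)|\le4\sigma_n(p)^2$. Applying~\eqref{eq:tilt} to the forward $p$-geodesic gives
\[
(q-p)\big(Z^p-ns(q)\big)\le F_n^p-F_n^q .
\]
Hence $Z^p-ns(p)\prec n^\beta\sigma_n(p)^2$. By Proposition~\ref{prop:U}, $F_n^p-\E F_n^p\prec n^{\beta/2}\sigma_n(p)$.

It remains to bound the mean, which we do by a doubling argument as in~\cite{Ale}. Cut a crossing of $[0,2n]$ at its first and last visits to column $n$. Using~\eqref{eq:vertical} and a union bound over the last visit,
\[
\E F_{2n}\ge2\,\E F_n-Cn^{\beta/2+\eps}\sigma_n .
\]
Iterate this, using $\E F_n=o(n)$ and~\eqref{eq:scaling}. We get
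\[
\E F_n\le Cn^{\beta/2+\eps}\sigma_n\sum_{i\ge0}2^{i(\beta/2+\eps-1/2)} .
\]
The series converges for small $\eps$, and~\eqref{eq:meanlower} gives the lower bound.
\end{proof}

\begin{cor}\label{cor:paths}
Let $\eps>0$. W.o.p. the following hold for all slopes.
\begin{enumerate}[label=(\alph*)]
\item Every path with horizontal displacement at most $2n$ has $D_p\ge-n^\eps\sigma_n(p)$.
\item If a path has displacement $(t,y)$ with $0\le t\le2n$, and $D_p\le Cn^\eps\sigma_n(p)$, then $|y-ts(p)|\le C'n^\eps\sigma_n(p)^2$.
\item If $q<q'$ and $\Gamma=n^\eps(\sigma_n(q)+\sigma_n(q'))/(q'-q)$, then $Z^{q'}\ge ns(q)-\Gamma$ and $Z^q\le ns(q')+\Gamma$. The same holds for backward geodesics.
\item If $Z^{q_-}<z\le Z^{q_+}$ for the forward geodesics from the origin, where $q_-<q_+$, then some $q\in[q_-,q_+]$ satisfies $T_n(0,z)\le\rho_q(n,z)+n^\eps\sigma_n(q)$.
\end{enumerate}
\end{cor}

\begin{proof}
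Defects are Lipschitz in the slope with constant $O(n^2)$, so it suffices to consider a grid of mesh $n^{-3}$.

For (a), a path from column $t$ to a column $t'>t$ consists of a crossing of $[t,t']$ and two pieces covered by~\eqref{eq:vertical}. Apply Proposition~\ref{prop:F} and~\eqref{eq:scaling}. Slabs of width less than $n^{\eps/2}$ are covered by Lemma~\ref{lem:basic}.

Part (b) follows from (a) and~\eqref{eq:tilt} with $q=p\pm a_n(p)/2$ and $q'=p$. Part (c) follows from~\eqref{eq:tilt} and Proposition~\ref{prop:F}.

For (d), take neighbouring grid points $q<q'$ with $Z^q<z\le Z^{q'}$. The backward $q$-geodesic to $(n,z)$ starts weakly above or weakly below the origin, so it meets one of these two forward geodesics. Follow that forward geodesic to the meeting point, and then the backward one. All three geodesics have $q$-defect at most $n^{\eps/2}\sigma_n(q)$. By (a), applied with $\eps/2$ to the discarded parts, the two parts we keep have defect at most $2n^{\eps/2}\sigma_n(q)$ each.
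\end{proof}

\subsection{Crossings between narrow windows}

A {\bf window} is an interval in a column. We now show that a crossing with both ends in prescribed narrow windows loses about $\sigma$ on average. The comparison with geodesics of nearby slopes is a familiar device in last-passage percolation; see~\cite{CP}.

\begin{prop}\label{prop:window}
Let $\eps>0$ be small, let $m$ be large, and suppose $\sigma:=\sigma_m(p)\ge m^{10\eps}$. Let $I$ and $J$ be windows in columns $0$ and $m$, of length at most $w=m^{-18\eps}\sigma^2$. Then the least $p$-defect of a crossing from $I$ to $J$ has expectation at least $m^{-8\eps}\sigma$.
\end{prop}

\begin{proof}
\emph{A regular interval of slopes.}
Put $\alpha=m^{4\eps}/\sigma$, $k=\lceil1/\eps\rceil$ and $\alpha_i=\alpha(1+i/k)$. The masses $\kappa_i=\kappa([p-\alpha_i,p+\alpha_i])$, $0\le i\le k$, lie between $\sigma^2/(4m)$ and a constant. So $\kappa_{i+1}\le Cm^\eps\kappa_i$ for some $i<k$. Put
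\[
W=m\kappa_i\ge\sigma^2/4,\qquad p_\pm=p\pm(\alpha_i+\alpha/2k).
\]
Let $z_+$ be the largest value of $ms(p+\alpha_i)$ and $z_-$ the smallest value of $ms(p-\alpha_i)$, so that $z_+-z_-=W$. For $q\in[p_-,p_+]$, the definition of $\sigma_m$ gives
\[
\sigma_m(q)\le Cm^{\eps/2}\sqrt W\le m^{-3\eps}\alpha W .
\]
By Corollary~\ref{cor:paths}(c), w.o.p., all forward and backward geodesics satisfy
\begin{equation}\label{eq:bracket}
Z^{p_+}\ge z_+-W/10,\qquad Z^{p_-}\le z_-+W/10 .
\end{equation}

\emph{Fixed end points.}
By~\eqref{eq:bracket}, Corollary~\ref{cor:paths}(d) and~\eqref{eq:tilt}, we have $g(z)\le C\alpha W$ on the middle half of $[z_-,z_+]$, where $g=g_m^p$. Any integer $z_0$ is at distance at least $W/5$ from some integer in this middle half.

Put $j=\lfloor m^{-4\eps}\alpha^{-2}\rfloor$, so that $m^{3\eps}\le j\le W/5$. Since $g$ is convex and nonnegative, $g(z_0\pm j)\le g(z_0)+C\alpha j$ for one choice of sign. Proposition~\ref{prop:L} gives
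\[
2g(z_0)\ge m^{-\eps}\sqrt j-C\alpha j ,
\]
and hence
\begin{equation}\label{eq:g}
g(z_0)\ge\tfrac13m^{-3\eps}/\alpha=\tfrac13m^{-7\eps}\sigma\qquad\text{for all }z_0 .
\end{equation}

\emph{Windows.}
Since $w=o(W)$, either all displacements from $I$ to $J$ are at least $z_-+W/5$, or all are at most $z_+-W/5$. The cases are symmetric, so assume the first. Put $y_0=\max I$ and $z_0=\min J$. Write $D(y,z)$ for the $p_-$-defect of the best crossing from $y$ to $z$.

Let $y\in I$ and $z\in J$. By~\eqref{eq:bracket}, the forward $p_-$-geodesic from $y_0$ ends below $z_0$, so it meets the best crossing from $y$ to $z_0$. Exchanging ends and applying Proposition~\ref{prop:U}, w.o.p.,
\[
D(y,z_0)\ge D(y_0,z_0)+F_m^{p_-}(y)-F_m^{p_-}(y_0)\ge D(y_0,z_0)-m^\eps\sqrt w .
\]
Likewise, the backward $p_-$-geodesic to $z_0$ starts above $y$, and so $D(y,z)\ge D(y,z_0)-m^\eps\sqrt w$.

Changing the slope from $p_-$ to $p$ changes these comparisons by at most $C\alpha w$. The total error is $O(m^{-4\eps}/\alpha)$, which is negligible compared with~\eqref{eq:g}.
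\end{proof}

\section{The highways and byways problem}\label{sec:highways}

\subsection{Disjoint fast crossings}

Fix a small $\eps>0$ and a constant $C_0$. Write $\sigma=\sigma_n(p)$. Call a crossing of $[n,2n]$ {\bf $p$-fast} if its $p$-defect is at most $C_0n^\eps\sigma$, and each of its vertices $(t,y)$ satisfies $|y-ts(p)|\le C_0n^\eps\sigma^2$.

\begin{lemma}\label{lem:BK}
For each slope $p$, w.o.p. there are at most $n^{100\eps}$ vertex-disjoint $p$-fast crossings.
\end{lemma}

\begin{proof}
If $\sigma\le n^{30\eps}$, it suffices to count the possible starting points. So assume $\sigma>n^{30\eps}$, and put
\[
K=\lceil n^{20\eps}\rceil,\qquad m=\lfloor n/K\rfloor,\qquad t_i=n+im .
\]
Divide the allowed part of each column $t_i$ into $Q\le Cn^{40\eps}$ windows of length $n^{-39\eps}\sigma^2$. By~\eqref{eq:scaling}, $\sigma_m(p)\ge\sigma/\sqrt{2K}$, so Proposition~\ref{prop:window} applies to these windows.

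For $1\le i\le K$, the $i$th {\bf piece} of a crossing runs to its first visit to column $t_i$, from its last earlier visit to column $t_{i-1}$. The {\bf itinerary} of the crossing lists the $2K$ windows that contain the end points of its pieces. By~\eqref{eq:vertical} and Corollary~\ref{cor:paths}(a), w.o.p. the pieces of every $p$-fast crossing have total defect at most $Cn^\eps\sigma$.

Fix an itinerary. Let $V$ be the sum, over the $K$ slabs, of the least defect of a crossing between the prescribed windows. By Proposition~\ref{prop:window},
\[
\E V\ge Kn^{-8\eps}\sigma/\sqrt{2K}\ge\tfrac12n^{2\eps}\sigma .
\]
The variable $V$ is a concave function of the clocks, and their law is log-concave. By Pr\'ekopa's theorem~\cite{Pre}, applied in finite boxes, $G(x)=\P(V\ge x)$ is log-concave. Jensen's inequality gives
\[
-\log G(\E V)\le\E[-\log G(V)]\le1 .
\]
So the decreasing event $\{V\le Cn^\eps\sigma\}$ has probability at most $1-1/e$. By the BK inequality~\cite{BK}, it has $L$ disjoint witnesses with probability at most $(1-1/e)^L$.

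Disjoint crossings are ordered from bottom to top, and the end points of their pieces come in the same order. The itinerary thus changes at most $2KQ$ times as we go through them. If there are more than $n^{100\eps}$ crossings, then at least $n^{39\eps}$ of them share an itinerary. This has probability at most $Q^{2K}(1-1/e)^{n^{39\eps}}$, which is $O(n^{-A})$ for every $A$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}

Put $n=\lceil2r\rceil$. Every infinite geodesic from the origin reaches the boundary of $[-2n,2n]^2$. By symmetry we may consider only those that first reach it on the right side, at a point $(2n,z)$ with $|z|\le2n$.

Such a geodesic contains a crossing of $[n,2n]$ that starts at its last visit $u$ to column $n$ before $(2n,z)$. Since $\tree_0$ is a tree, crossings with different starting points $u$ are disjoint. We bound the number of these starting points.

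\emph{Classes of slopes.}
Put $q_0=-p_0$ and $q_{i+1}=q_i+a_n(q_i)/2$, and stop on passing $p_0$. Consider the indices with $a_n(q_i)\in[a,2a)$. These points are $a/2$-separated, so there are $O(1/a)$ of them. The intervals $[q_i-2a,q_i+2a]$ have bounded overlap, and each has $\kappa$-mass at least $1/(4na^2)$. So there are also $O(na^2)$ of them. Summing $\min(1/a,na^2)$ over dyadic $a$, there are $O(n^{1/3})$ points $q_i$ in all.

\emph{Every highway is fast for some class.}
By Corollary~\ref{cor:paths}(c) and the choice of $p_0$, w.o.p. the geodesics of the slab $[0,2n]$ satisfy $Z^{-p_0}<-2n$ and $Z^{p_0}>2n$. By (d), there is $q\in[-p_0,p_0]$ such that the geodesic from the origin to $(2n,z)$ has $q$-defect at most $Cn^\eps\sigma_n(q)$.

Choose $i$ with $q_i\le q\le q_{i+1}$. Then $\sigma_n(q)$ and $\sigma_n(q_i)$ are comparable, and $n|s(q)-s(q_i)|\le4\sigma_n(q_i)^2$. By (b) and~\eqref{eq:tilt}, the $q_i$-defect of the geodesic is at most $Cn^\eps\sigma_n(q_i)$. By (a), the same holds for its initial segments and for its crossing of $[n,2n]$. By (b), this crossing is $q_i$-fast, for a suitable $C_0$.

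Lemma~\ref{lem:BK} now shows that w.o.p. there are $O(n^{1/3+100\eps})$ starting points $u$.

\emph{Edges on the circle.}
We have $\mu(u)\ge2r\bar\mu$, while $\mu\le\sqrt2\,r\bar\mu$ on the circle. By Lemma~\ref{lem:basic}, all edges of the infinite geodesic that meet the circle come before $u$. We claim that w.o.p. they lie within distance $n^\eps$ of each other.

Suppose instead that $v$ precedes $v'$ on the geodesic, that both are within distance $1$ of the circle, and that $|v'-v|\ge n^\eps$. By Lemma~\ref{lem:chord}, the vectors $v$, $v'$ and $v'-v$ have almost the same normal. Moreover $v'-v$ is almost orthogonal to $v+v'$. In the limit, one supporting functional would touch the shape in two orthogonal directions, and hence along an arc containing both an axis and a diagonal. This is impossible, since the normals in those directions differ.

Thus each $u$ accounts for $O(n^{2\eps})$ edges, and $f_r\le Cn^{1/3+102\eps}$ w.o.p. This holds simultaneously for all $r$ with $\lceil2r\rceil=n$. The almost sure bound follows from the Borel--Cantelli lemma, and the bound on the mean from $f_r\le Cr$. \qed

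\subsection{Proof of Theorem~\ref{thm:lower}}

We adapt Newman's argument for the straightness of geodesics~\cite{New}. By the hypothesis and Egorov's theorem, there is a compact set $S$ of slopes, of positive measure, on which $s'(p)\in[1/C,C]$ and
\[
s(q)-s(p)=(s'(p)+o(1))(q-p)\qquad\text{as }q\to p,
\]
uniformly in $p\in S$.

Fix $\eta\in(0,1/10)$ and a large constant $C_1$. Put $d=d_n=n^{-1/3+\eta}$, and take $\eps$ much smaller than $\eta$. If $p\in S$ and $|q-p|\le C_1d$, then $\sigma_n(q)=O(\sqrt{nd})$, and so $n^\eps\sigma_n(q)=o(nd^2)$. Define the convex function
\[
h(u)=\max_{|x|\le C_1d}\big[xu-\tfrac12ns'(p)x^2\big].
\]
It equals $u^2/(2ns'(p))$ for $|u|\le10nd$. For a path with displacement $(t,ts(p)+u)$, $t\le2n$, and for $q=p+x$ with $|x|\le C_1d$,
\begin{equation}\label{eq:quadratic}
D_p=D_q+xu-\tfrac12ts'(p)x^2+o(nd^2).
\end{equation}

By Corollary~\ref{cor:paths}(a) and~\eqref{eq:quadratic}, w.o.p. every path with displacement $(n,ns(p)+u)$ has $D_p\ge h(u)-o(nd^2)$.

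Now consider the geodesic from the origin to a vertex $(2n,2ns(p)+u)$ with $|u|\le2nd_{2n}$. By (c), part (d) of the corollary applies with $q_\pm=p\pm C_1d$. So by~\eqref{eq:quadratic}, this geodesic has $D_p\le2h(u/2)+o(nd^2)$. If it visits $(n,ns(p)+u')$, then
\[
h(u')+h(u-u')\le2h(u/2)+o(nd^2).
\]
Hence $u'=u/2+o(nd)$, and
\[
|u'|\le\big(2^{-1/3+\eta}+o(1)\big)nd\le nd_n .
\]

Apply this at the scales $2^in$ in decreasing order, starting from the geodesic to $(2^Jn,\lfloor2^Jns(p)\rfloor)$. Then let $J\to\infty$ along a subsequence. The failure probabilities are summable. So w.o.p. some infinite geodesic from the origin visits column $n$ within $nd$ of $(n,ns(p))$.

Take $n=\lfloor cr\rfloor$, with $c$ so small that all these points lie inside the circle. Choose at least $c'/d$ slopes in $S$ that are $C'd$-separated, with $C'$ large. The corresponding points of column $n$ are at least $nd$ apart. By Lemma~\ref{lem:chord}, no geodesic from the origin contains two of them. The corresponding infinite geodesics therefore leave the disc for the last time through distinct edges. Thus $f_r\ge c''r^{1/3-\eta}$ w.o.p. Together with Theorem~\ref{thm:upper} and the Borel--Cantelli lemma, this completes the proof. \qed

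\end{document}
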